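\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Conformally maximal metrics on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda_k(\cC)$ be the supremum of $\lambda_k\cdot\mathrm{Area}$ over a
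conformal class $\cC$ on the $2$-torus. We prove that
$$\Lambda_k(\cC)=\Lambda_{k-1}(\cC)+8\pi$$
for every $\cC$ and every even $k$, and that the supremum is then never
attained. For every odd $k\ge3$ there are classes in which the identity fails
and the supremum is attained. The main tools are the spectral curve of a
harmonic torus in a sphere and its Baker--Akhiezer function.
\end{abstract}
\maketitle

\section*{Introduction}

Harmonic maps into spheres govern the isoperimetric problem for the eigenvalues
$0=\lambda_0<\lambda_1\le\cdots$ of a closed surface. Let $\Lambda_k(\cC)$ be
the supremum of $\lambda_k\cdot\mathrm{Area}$ over a conformal class $\cC$.
Colbois and El Soufi \cite{CE} showed, by attaching a round sphere, that
$\Lambda_k(\cC)\ge\Lambda_{k-1}(\cC)+8\pi$. By the work of Petrides
\cite{Pe1,Pe2} and of Karpukhin, Nadirashvili, Penskoi and Polterovich
\cite{KNPP2}, strict inequality implies that the supremum is attained, by a
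metric coming from a harmonic map. One is thus led to ask, for a given surface,
for which $k$ a maximal metric can exist. On the sphere \cite{KNPP1} and on the
projective plane \cite{Ka1} the answer is $k=1$ only. Both proofs compare the
energy of a harmonic sphere with its spectral index, as Ejiri \cite{Ej} had
done. In genus two there are classes with a maximal metric for $\lambda_2$
\cite{KNPP2}.

For the torus, Nadirashvili \cite{Na} proved that the supremum $\Lambda_1(T^2)$
over all classes is $8\pi^2/\sqrt3$. Kao, Lai and Osting \cite{KLO} conjectured
from computations that $\Lambda_k(T^2)=\Lambda_{k-1}(T^2)+8\pi$ for all
$k\ge2$. After the estimates of \cite{EG,Kang1}, the case $k=2$ was proved by
Pigazzini \cite{Pi}. Kang \cite{Kang2} determined $\Lambda_2(\cC)$ for the
classes whose modulus lies on the unit circle, and gave upper bounds in the
others. Rotationally symmetric critical metrics were studied by Morozov
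\cite{Mo}. To our knowledge the existence of maximal metrics has remained open
for $k=2$ in a general class, and for every $k\ge3$.

Harmonic tori, on the other hand, belong to the theory of integrable systems
\cite{PS,Hi,Bu}. For totally real minimal tori in $\mathbb CP^2$, H.~Ma and
Y.~Ma \cite{MM} use ellipticity on the compact torus to obtain a spectral curve
of finite genus, with one holomorphic and one separating antiholomorphic
involution. Following Sharipov \cite{Sh}, they then rebuild a smooth surface
from any point of a distinguished real torus in the Prym variety. Krichever and
Nekrasov \cite{KN} showed that a harmonic torus in a sphere has a curve of a
similar kind, namely the Fermi curve of its Schr\"odinger operator. We use the
freedom in the choice of the point. A point fixed by the holomorphic involution
gives an \emph{even} potential with the same integral, and an even potential
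descends to the sphere.

In this way we prove that a harmonic map $f:T^2\to S^n$ of spectral index $N$
satisfies
$$\int_{T^2}|df|^2\le16\pi\lceil N/2\rceil .$$
We deduce that \emph{$\lambda_k$ has a maximal metric in some conformal class on
the torus if and only if $k$ is odd}. For even $k$ the identity
$\Lambda_k(\cC)=\Lambda_{k-1}(\cC)+8\pi$ holds in every class
(Theorem~\ref{t:even}). This determines $\Lambda_2$ in terms of $\Lambda_1$ on
all tori, and proves every even step of the Kao--Lai--Osting recursion. For each
odd $k\ge3$ the identity fails on some long tori (Theorem~\ref{t:odd}). The odd
steps of the conjecture, which concern the supremum over all classes, remain
open; Theorem~\ref{t:odd} shows that they cannot be proved class by class.

Section 1 collects the known results that we use. In Section 2 we construct a
compact operator which commutes with the Bloch problem and detects the sign of
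the Schr\"odinger operator. Section 3 builds the spectral curve and bounds the
index from below. In Section 4 we construct the even potential. Sections 5 and 6
treat even and odd $k$ respectively.

\section{Conformal eigenvalues and harmonic maps}

Let $(M,g)$ be a closed surface with conformal class $\cC$. For a bounded real
function $V$, let $N(V)$ be the index of the form
$$Q_V(\varphi)=\int_M\big(|d\varphi|^2-V|\varphi|^2\big).$$
For a harmonic map $f:M\to S^n$ put $E(f)=\int|df|^2$. Its \emph{spectral
index} is $N(f)=N(|df|^2)$. A \emph{maximal metric} for $\lambda_k$ is a metric
in $\cC$, possibly with finitely many conical points, which attains
$\Lambda_k(\cC)$. We use the following results, in which $k\ge1$.
\begin{itemize}
\item[(F1)] $\Lambda_k(\cC)=\sup\{\int V:\ V\in L^\infty,\ N(V)\le k\}$. Here
$V$ may change sign (\cite{GNS}, \cite[\S2.2]{KNPP2}).
\item[(F2)] $\Lambda_k=8\pi k$ on the sphere \cite{KNPP1}, and
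$\Lambda_k(\cC)\le16\pi k$ on the torus \cite{KNPP2}.
\item[(F3)] $\Lambda_{k+1}(\cC)\ge\Lambda_k(\cC)+8\pi$ \cite{CE}. If the
inequality is strict, $\lambda_{k+1}$ has a maximal metric \cite{Pe2,KNPP2}. The
eigenvalue $\lambda_1$ always has one, and $\Lambda_1(\cC)>8\pi$ unless $M$ is a
sphere \cite{Pe1}.
\item[(F4)] If $\lambda_k$ has a maximal metric, there is a harmonic map
$f:M\to S^n$ with $E(f)=\Lambda_k(\cC)$ and $N(f)\le k$ \cite{EI,Ko,KNPP2}.
\end{itemize}

Until Section 5 we fix a flat torus $T=\C/\Gamma$ and a nonconstant harmonic map
$f=(f_l):T\to S^n$. Thus
\begin{equation}\label{harm}
f_{z\bar z}+vf=0,\qquad v=f_z\cdot f_{\bar z}=\tfrac14|df|^2 .
\end{equation}
We write $\av{\cdot}$ for the mean over $T$ and
$(\varphi,\chi)=\av{\varphi\bar\chi}$. Then $E(f)=4|T|\av v$, and $N(f)$ is the
index of $H=-\p\db-v$. The comparison of $E(f)$ with $N(f)$ has three steps:
\begin{itemize}
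\item[(i)] attach to $f$ a Riemann surface $X$ and an integer $m\ge1$;
\item[(ii)] show that $N(f)\ge2m-1$;
\item[(iii)] show that $E(f)\le16\pi m$.
\end{itemize}

\section{Bloch functions and a commuting operator}

For $b\in\C$ put $e_b=e^{i(\bar bz+b\bar z)}$. Let $\Gamma^*$ be the lattice of
those $b$ for which $e_b$ is $\Gamma$-periodic. The torus $J=\C/\Gamma^*$ has
area $\pi^2/|T|$. A \emph{Bloch function of momentum} $b$ is a function
$e_b\varphi$ with $\varphi$ periodic. In terms of $\varphi$, the operators $\db$
and $H$ become
$$D_b=\db+ib,\qquad H_b=-(\p+i\bar b)D_b-v=D_b^*D_b-v .$$
The operator $D_b$ is invertible for $b\notin\Gamma^*$. Every smooth Bloch
function satisfies $\|\chi_z\|=\|\chi_{\bar z}\|$. In the next definition and
lemma, $v$ may be any smooth real function on $T$.

\begin{defn}
A \emph{unit family} for $v$ is a continuous family of Bloch solutions $\psi_t$
of $H\psi=0$, indexed by a compact space with a finite measure $dt$, such that
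$$\int|\psi_t|^2dt=1,\qquad
\int\bar\psi_t\,\p\psi_t\,dt=\int\bar\psi_t\,\db\psi_t\,dt=0 .$$
\end{defn}

Differentiating the last two identities gives
\begin{equation}\label{pos}
\int|\p\psi_t|^2dt=\int|\db\psi_t|^2dt=v .
\end{equation}

\begin{lemma}\label{l:id}
Let $\psi_t$ be a unit family, and let $\chi$ be a smooth Bloch function such
that no $\chi\psi_t$ has momentum $0\in J$. Put
$K\chi=\int\bar\psi_t\,\db^{-1}(\chi\,\db\psi_t)\,dt$. Then
\begin{equation}\label{lyap}
\re(H\chi,\chi-2K\chi)=\int\|\db^{-1}(\psi_tH\chi)\|^2dt\ \ge0 .
\end{equation}
\end{lemma}

\begin{proof}
For $\psi=\psi_t$ set
$$p=\psi\chi_z-\chi\psi_z,\quad q=\psi\chi_{\bar z}-\chi\psi_{\bar z},\quad
\theta=\db^{-1}q,\quad y=p+\theta_z .$$
Then $\theta=\psi\chi-2\db^{-1}(\chi\psi_{\bar z})$, so
$\int\bar\psi\theta\,dt=\chi-2K\chi$. Moreover
$y_{\bar z}=p_{\bar z}+q_z=-2\psi H\chi$ and $\|\theta_z\|=\|q\|$. Hence
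$$\re(\psi H\chi,\theta)=\tfrac12\re(y,\theta_z)
=\tfrac14\big(\|y\|^2+\|q\|^2-\|p\|^2\big).$$
By \eqref{pos}, both $\int\|p\|^2dt$ and $\int\|q\|^2dt$ equal
$\|\chi_z\|^2+\av{v|\chi|^2}$. Integration in $t$ gives \eqref{lyap}.
\end{proof}

The components of $f$ form a unit family. For $b\notin\Gamma^*$ we accordingly
define, on periodic functions,
$$K_b=\sum_lf_l\,D_b^{-1}f_{l\bar z},\qquad R_b=1-2K_b,\qquad
A_b=i\p+iD_b^{-1}v,$$
where functions act by multiplication. The function $e^{i(az+b\bar z)}\varphi$
is annihilated by $H$ exactly when $\varphi$ lies in the kernel of
$$S(a,b)=(\p+ia)D_b+v=iD_b(a-A_b).$$
In that case
\begin{equation}\label{Hu}
H_b\varphi=iu\,D_b\varphi,\qquad u:=a-\bar b .
\end{equation}
Separating the constant Fourier mode, we have near $b=0$
\begin{equation}\label{pole}
A_b\varphi=b^{-1}\av{v\varphi}+\hat A_b\varphi,
\end{equation}
with $\hat A_b:H^1\to L^2$ holomorphic in $b$. If $H_0\varphi=0$, then
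$\av{v\varphi}=0$ and $\hat A_0\varphi=0$.

The operator $K_b$ gains one derivative, so it is compact on each Sobolev space.
Let $\cN_b$ be the sum of the generalized eigenspaces of $R_b$ whose eigenvalues
have negative real part. It is a finite-dimensional space of smooth functions.
Part (2) below is the inertia argument of Lyapunov and Ostrowski--Schneider
\cite{OS}.

\begin{lemma}\label{l:op}
Let $b\notin\Gamma^*$.
\begin{itemize}
\item[(1)] $A_b$ and $R_b$ commute on smooth functions.
\item[(2)] The form $(H_b\varphi,\varphi)$ is nonpositive on $\cN_b$. An
eigenvector of $R_b$ with eigenvalue in $i\R$ lies in $\ker H_b$. If $H_b$ is
invertible and has a negative eigenvalue, then $\cN_b\ne0$.
\item[(3)] If $(a,\rho)$ is a joint eigenvalue of $(A_b,R_b)$ and $\rho\ne1$,
then $(-a,\rho)$ is a joint eigenvalue of $(A_{-b},R_{-b})$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Write $D=D_b$ and $G=D^{-1}$, and leave the sums over $l$ implicit. From
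$f_{\bar z}=[D,f]$ and $vf=-[D,f_z]$ we get
$$K_bGv=Gv-fGfv,\qquad GvK_b=Gv-f_zGf_{\bar z}.$$
Also $[\p,K_b]=f_zGf_{\bar z}-fGfv$. Therefore $[\p+Gv,K_b]=0$.

(2) By \eqref{lyap}, the form $(H_b\varphi,\varphi)$ is nondecreasing along the
flow $e^{sR_b}$ on $H^2$. On $\cN_b$ this flow tends to $0$ as $s\to+\infty$,
which gives the first assertion. For an eigenvector with imaginary eigenvalue
the left side of \eqref{lyap} vanishes. So $f_lH_b\varphi=0$ for all $l$, which
gives the second. If $H_b$ is invertible and $\cN_b=0$, the spectrum of $R_b$
therefore lies in the open right half-plane. The flow then tends to $0$ as
$s\to-\infty$, and $H_b\ge0$.

(3) For the bilinear pairing $\av{\varphi\chi}$ we have $D_b^t=-D_{-b}$. Using
$f\cdot f_{\bar z}=0$ and $f_{\bar z}=[D_{-b},f]$, we find
$$K_b^tD_{-b}=D_{-b}K_{-b},\qquad A_b^tD_{-b}=-D_{-b}A_{-b}.$$
Thus $\av{\varphi\,D_{-b}\chi}$ is a perfect pairing between the
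finite-dimensional generalized $\rho$-eigenspaces of $R_b$ and $R_{-b}$. Under
it, $-A_{-b}$ is the transpose of $A_b$.
\end{proof}

\section{Spectral curve}

Let $\mathcal M$ be the quotient of $\C^2\ni(a,b)$ by the translations
$(\bar\xi,\xi)$, $\xi\in\Gamma^*$. The coordinates $(b,u)$ identify it with
$J\times\C$ as a real manifold. Multiplication by $e_{-\xi}$ intertwines the
operators $S$, $H_b$, $R_b$ at equivalent points.

The family $S(a,b):H^2\to L^2$ is holomorphic and Fredholm of index $0$. It is
invertible somewhere. Indeed, fix $b\notin\Gamma^*$ and let $a\to\infty$ at a
fixed distance from the spectrum of $i\p$. Then $(a-i\p)^{-1}$ is bounded and
tends strongly to $0$, so its product with the compact operator $D_b^{-1}v$
tends to $0$ in norm. Hence the locus where $S$ is not invertible is an analytic
curve $\mathcal F\subset\mathcal M$, the \emph{Fermi curve}.

Normalize $\mathcal F$ and discard any component on which $b$ is constant.
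Outside a discrete set, the spaces $\ker S$ form a holomorphic vector bundle,
which extends across that set as a subbundle of $H^2$. By Lemma~\ref{l:op}(1),
$R_b$ is a meromorphic endomorphism of this bundle. Let $Y$ be the Riemann
surface, possibly disconnected, of its eigenvalues $\rho$. By construction:
\begin{itemize}
\item $Y\to\mathcal M$ is proper, $\rho$ is meromorphic on $Y$, and
$(b,u,\rho)$ is injective outside a discrete set;
\item near each point of $Y$ there is a nonzero holomorphic family $\varphi(p)$
which, where $b\ne0$, is a joint eigenvector with eigenvalue $(a,\rho)$;
\item for all but countably many $b$, every joint eigenvalue of $(A_b,R_b)$
comes from a point of $Y$.
\end{itemize}
Let $X^\circ$ be the closure of $\{\re\rho<0\}$ in $Y$. Near a zero of
$b:Y\to J$ we always use the branch of $b$ which vanishes there, and
$a=u+\bar b$.

\begin{proposition}\label{p:curve}
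By adding one interior point $P$ to $X^\circ$ we obtain a compact connected
Riemann surface $X$, with analytic and possibly empty boundary, such that:
\begin{itemize}
\item[(1)] $u=0$ on $\p X$;
\item[(2)] $b$ has a simple zero at $P$, $ab\to\av v$ at $P$, and the
eigenvector extends holomorphically in $H^1$ with $\varphi(P)=1$;
\item[(3)] $X$ has a holomorphic involution $\sigma$ with $\sigma P=P$,
$b\circ\sigma=-b$ and $u\circ\sigma=-u$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The boundary.} On a component of $Y$ where $\rho$ is constant, $X^\circ$
has no boundary. On the other components the boundary is
$\rho^{-1}(i\R\cup\infty)$. There $u=0$, by Lemma~\ref{l:op}(2), \eqref{Hu} and
continuity. At a boundary point choose a coordinate $t$ in which a M\"obius
transform of $\rho$, real along the boundary, equals $t^e$. We have $a=\bar b$
on each of the $e$ lines where $t^e$ is real. By reflection,
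$a(t)=\overline{b(e^{2\pi ij/e}\bar t)}$ for every $j$. So $a$, $b$ and $\rho$
are invariant under rotation by $2\pi/e$. Injectivity forces $e=1$, and the
boundary is smooth.

\emph{The end.} Take $b\neq0$ in a compact fundamental domain with $0$ in its
interior. By Lemma~\ref{l:op}(2),
\begin{equation}\label{H1}
\|\varphi\|_{H^1}\le C\|\varphi\|\qquad(\varphi\in\cN_b),
\end{equation}
with $C$ independent of $b$. Consider a sequence of unit eigenvectors
$\varphi\in\cN_b$ of $A_b$, with $b$ varying and eigenvalues $a\to\infty$. A
subsequence converges in $L^2$, and the equation $S(a,b)\varphi=0$ gives
$D_b\varphi\to0$ in $H^{-1}$. Hence $b\to0$ and the limit is a nonzero constant.
The mean of the equation is $ab\av\varphi=\av{v\varphi}$, so $ab\to\av v$.

Thus, if $u_0$ is large, an eigenvalue of $A_b|\cN_b$ with $|u|>u_0$ can occur
only for small $b$, and it satisfies
\begin{equation}\label{large}
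\tfrac12\av v\le|ab|\le2\av v .
\end{equation}
By \eqref{pole} and \eqref{H1}, the second exterior power of $A_b|\cN_b$ has
norm $O(|b|^{-1})$. Two eigenvalues satisfying \eqref{large} would have a
product of order $|b|^{-2}$. So, after increasing $u_0$, there is at most one,
counted with multiplicity.

It follows that $b$ is injective on the open set $X^\circ\cap\{|u|>u_0\}$, and
by \eqref{large} it has no zero there. For small $\delta$, \eqref{large} also
shows that the part of this set where $|b|<\delta$ maps properly to the disc
$0<|b|<\delta$, and that the rest of $X^\circ$ is compact. This part is
therefore either empty or a punctured disc. In the second case we fill in the
puncture $P$. The eigenvector of mean $1$ is bounded in $H^1$ and tends to $1$
in $L^2$, which gives (2).

\emph{Connectedness.} The function $u=a-\bar b$ is harmonic, and is not constant
on any component, since $b$ is not. By (1) and the maximum principle, $X^\circ$
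has no compact component. It remains to see that $X^\circ$ is not empty. The set
$\{u=0\}$ has measure zero in $Y$, so $H_b=-S(\bar b,b)$ is invertible for
almost every $b$. For small $b$ we have $(H_b1,1)<0$. Lemma~\ref{l:op} then
gives a joint eigenvector in $\cN_b$, and hence a point of $X^\circ$.

Finally, by Lemma~\ref{l:op}(3) the map $(b,u,\rho)\mapsto(-b,-u,\rho)$ lifts to
the union of the components of $Y$ on which $\rho\not\equiv1$. This gives (3).
\end{proof}

For a zero $q\in X$ of $b$, let $\nu_q=\max(0,\ord_qb-\ord_qa)$ be the order of
the pole of $a/b$ at $q$. Then $\nu_P=2$. If $q\in\p X$ then $\nu_q=0$, because
$|a|=|b|$ along $\p X$. Also $\nu_{\sigma q}=\nu_q$, and $\nu_q$ is even when
$\sigma q=q$, because $a/b$ is $\sigma$-invariant. So we may define an integer
$m\ge1$ by
\begin{equation}\label{m}
2m=\sum_{b(q)=0}\nu_q .
\end{equation}

\begin{proposition}\label{p:index}
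$N(f)\ge2m-1$.
\end{proposition}

\begin{proof}
In this proof $q$ runs over the interior zeros of $b$. For small $\beta\ne0$,
let $\mathcal V_\beta\subset\cN_\beta$ be spanned by the vectors $\varphi(p)$
with $b(p)=\beta$ and $p$ near some $q$. Their joint eigenvalues are distinct,
so $\dim\mathcal V_\beta=\sum_q\ord_qb$. If $b=t^e$ near $q$, write
$\varphi=\sum_{j<e}t^j\varphi_j(t^e)$. The vectors $\varphi_j(\beta)$ have the
same span as the $e$ corresponding vectors $\varphi(p)$. Hence $\mathcal V$
extends across $\beta=0$ as a holomorphic subbundle of $H^1$.

By continuity $H_0$ is nonpositive on $\mathcal V_0$. With
$d=\dim(\mathcal V_0\cap\ker H_0)$ this gives
$$N(f)\ge\sum_q\ord_qb-d .$$

The eigenvector near $P$ is a section $\varphi_P$ of $\mathcal V$ with
$\varphi_P(0)=1$. It spans an $A_\beta$-invariant line subbundle. For any
holomorphic section $\varphi$ of $\mathcal V$, \eqref{pole} gives
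$$A_\beta\varphi-\beta^{-1}\av{v\varphi}\varphi_P
=\hat A_\beta\varphi-\av{v\varphi}\,\frac{\varphi_P-1}{\beta}.$$
The right side is holomorphic at $\beta=0$, and it vanishes there if
$\varphi(0)\in\ker H_0$. So $A_\beta$ induces a holomorphic endomorphism
$A'_\beta$ of $\mathcal V/\C\varphi_P$. Since $1\notin\ker H_0$, we have
$\dim\ker A'_0\ge d$. Therefore $\det(A'_\beta+s\beta)$ vanishes to order at
least $d$ at $\beta=0$, for every $s\in\C$.

This determinant is the product of $a(p)+s\beta$ over the points $p$ near the
zeros $q\ne P$. For generic $s$ its order is
$\sum_{q\ne P}\min(\ord_qa,\ord_qb)$. We conclude that
$N(f)\ge1+\sum_{q\ne P}\nu_q=2m-1$.
\end{proof}

If $X$ is closed, it is a curve of elliptic Calogero--Moser type (compare
\cite{KN}), and step (iii) is a count of zeros and poles.

\begin{proposition}\label{p:closed}
If $\p X=\emptyset$, then $E(f)\le16\pi m$.
\end{proposition}

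\begin{proof}
Let $d$ be the degree of $b:X\to J$, and let $\zeta,\wp$ be the Weierstrass
functions of $\Gamma^*$. By Legendre's relation,
$\zeta(b+\xi)=\zeta(b)+c\,\xi+\kappa\bar\xi$ for $\xi\in\Gamma^*$, where $c$ is a
constant and $\kappa=|T|/\pi$. So $\kappa a+cb-\zeta(b)$ is a single-valued
meromorphic function on $X$. The residue theorem for its product with $db$ gives
$d=\kappa\av v=E(f)/4\pi$.

For a half period $\omega\notin\Gamma^*$, consider the meromorphic function
$$\big(\kappa a+cb-\zeta(b-\omega)-\zeta(\omega)\big)^2-\wp(b-\omega)+\wp(\omega).$$
It has a double pole at $P$. Over $\omega$ it is $O(|b-\omega|^{-1})$, and it
has no other poles. Its degree is thus at most $d+2$. At each zero $q\ne P$ of
$b$ it vanishes to order at least $2\min(\ord_qa,\ord_qb)$. By \eqref{m} these
numbers add up to $2(d-2m+1)$. Hence $d\le4m$.
\end{proof}

\section{Baker--Akhiezer function and an even potential}

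Suppose now that $\p X\ne\emptyset$. We construct a new potential from $X$ by
the method of Veselov and Novikov \cite{VN}, adapted to allow further fixed
points of $\sigma$. As in \cite{Sh,MM}, its regularity comes from a differential
which is positive on the real ovals.

Let $\hat X$ be the double of $X$, with genus $\hat g$ and antiholomorphic
involution $\tau$. The involution $\sigma$ extends and commutes with $\tau$.
Since $a=\bar b$ on $\p X$, the map $(a,b)$ extends holomorphically to
$\hat X\setminus\{P,\tau P\}\to\mathcal M$, with
$(a,b)\circ\tau=(\bar b,\bar a)$. Let $F=\{P,Q_1,\dots,Q_s\}$ be the set of
fixed points of $\sigma$ in $X$. They are interior points, since $\sigma$
preserves $X$. At each $Q_j$ we have $u=0$, and $2b=0$ in $J$.

Line bundles on an open Riemann surface are trivial. So there is a meromorphic
differential on a neighbourhood of $X/\sigma$ with simple poles at the image of
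$F$, and no other zeros or poles. Its pullback $\alpha$ is $\sigma$-invariant,
with simple poles on $F$ and no other zeros or poles. Define a line bundle $\cL$
on $\hat X$ by a frame $\sqrt\alpha$ over $X$ and a frame $\tau\sqrt\alpha$ over
$\tau X$, glued along the oriented boundary by
$$\tau\sqrt\alpha=(|\alpha|/\alpha)\sqrt\alpha .$$
Then $\cL^2=K_{\hat X}(F+\tau F)$, so $\deg\cL=\hat g+s$. The involution
$\sigma$ acts on $\cL$, fixing both frames, and $\tau$ acts antilinearly,
exchanging them. For a section $\psi$, the product $\psi\cdot\tau\psi$ is a
nonnegative density on $\p X$, which we write $|\psi|^2$. Choose vectors
$\epsilon_0\in\cL_P$ and $\epsilon_j\in\cL_{Q_j}$ with
$$2\pi i\Res\epsilon_0^2=1,\qquad 2\pi i\Res\epsilon_j^2=-1 .$$

For $z\in\C$, let $\mathcal W_z$ be the space of holomorphic sections $\psi$ of
$\cL$ over $\hat X\setminus\{P,\tau P\}$ such that
$$\phi=e^{-i(az+b\bar z)}\psi$$
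extends holomorphically to $P$ and $\tau P$. Here we take the branches with
$b(P)=0$ and $a(\tau P)=0$. This is the space of sections of a line bundle of
degree $\hat g+s$, so $\dim\mathcal W_z\ge s+1$. The antilinear involution
$\sigma\tau$ preserves $\mathcal W_z$, and we call its fixed vectors
\emph{real}. Write $\phi(P)=c\,\epsilon_0$ and $\psi(Q_j)=\psi_j\epsilon_j$.

For real $\psi$, the differential $\psi\cdot\sigma\psi$ is holomorphic on $X$
apart from simple poles on $F$, and it equals $|\psi|^2$ on $\p X$. The residue
theorem gives
\begin{equation}\label{unit}
c^2=\int_{\p X}|\psi|^2+\sum_j\psi_j^2 .
\end{equation}
So $\psi\mapsto(\re c,\im\psi_1,\dots,\im\psi_s)$ is injective on real sections.
It follows that $\dim\mathcal W_z=s+1$ for every $z$, and that the real sections
with all $\psi_j$ real form a line. By \eqref{unit}, $c$ is real on this line.

\begin{defn}
The \emph{Baker--Akhiezer function} $\psi(p,z)$ is the real section in
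$\mathcal W_z$ with $c=1$ and all $\psi_j$ real.
\end{defn}

It is smooth in $z$, because $\dim\mathcal W_z$ is constant.

\begin{lemma}\label{l:BA}
There is a smooth even function $w\ge0$ on $T$ with $\av w=\av v$ and
$\psi_{z\bar z}+w\psi=0$. For any branch of $(a,b)$, the function $\phi(p,z)$ is
$\Gamma$-periodic, and $\psi(\sigma p,z)=\psi(p,-z)$. The values of $\psi$ on
$\p X$, together with the $\psi_j$, form a unit family for $w$.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$, the function $e^{i(a\gamma+b\bar\gamma)}$ is
single-valued, is real for $\sigma\tau$, and equals $\pm1$ at each $Q_j$. By
uniqueness, $\psi(p,z+\gamma)=e^{i(a\gamma+b\bar\gamma)}\psi(p,z)$. Thus $\phi$
is periodic. Uniqueness in $\mathcal W_{-z}$ likewise gives
$\psi(\sigma p,z)=\psi(p,-z)$.

Near $P$, in a frame extending $\epsilon_0$, write $\phi=1+\eta(z)b+O(b^2)$.
Then
$$(\p+ia)D_b\phi=-\av v+i\av v\,\eta_{\bar z}+O(b).$$
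The section $\psi_{z\bar z}$ is fixed by $\sigma\tau$, so it has the required
behaviour at $\tau P$ as well as at $P$. Its values at the $Q_j$ are real. Hence
$\psi_{z\bar z}=-w\psi$, where $w=\av v(1-i\eta_{\bar z})$ is real. It is
periodic with mean $\av v$, and it is even by the symmetry of $\psi$.

Equation \eqref{unit} with $c=1$ is the first condition for a unit family. Here
$\p X$ carries the measure $|\alpha|$ and each $Q_j$ has mass $1$. The $\psi_j$
are real, and for $p\in\p X$ the solution at $\sigma p$ is the conjugate of the
solution at $p$, up to a constant of modulus $1$. So the other conditions follow
by differentiating \eqref{unit}. Finally $w\ge0$ by \eqref{pos}.
\end{proof}

For the rest of this section, $H_\beta$ and $K_\beta$ denote the operators of
Lemma~\ref{l:id} at momentum $\beta$ for the potential $w$ and this unit family.

\begin{lemma}\label{l:evenindex}
On smooth even functions, $H_0=-\p\db-w$ has index at most $m$.
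\end{lemma}

\begin{proof}
Let $\chi$ be smooth and even. Suppose that $-\beta\in J$ is neither in
$b(\p X\cup F)$ nor a critical value of $b$. Consider
$$\Omega(p)=\phi(\sigma p)\,D_{\beta+b(p)}^{-1}\big(\chi\,D_{b(p)}\phi(p)\big),$$
with opposite branches of $(a,b)$ at $p$ and $\sigma p$. This does not depend on
the branch. It is a meromorphic differential on $X$ with values in functions on
$T$, and by definition
$$K_\beta\chi=\int_{\p X}\Omega-2\pi i\sum_j\Res_{Q_j}\Omega .$$
There is no pole at $P$, because $D_b\phi$ vanishes there. The remaining poles
lie where $b=-\beta$, and come from the singular part
$\av{\,\cdot\,}/\big(i(\beta+b)\big)$ of $D_{\beta+b}^{-1}$. Put
$g(p)=\av{\chi\,D_{b(p)}\phi(p)}$, a local holomorphic section of $\cL$. The
residue theorem and \eqref{Hu} give
\begin{equation}\label{HK}
\begin{split}
K_\beta\chi&=2\pi\sum_{b(p)=-\beta}\frac{g(p)\,\phi(\sigma p)}{db(p)},\\
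H_\beta K_\beta\chi&=-2\pi i\sum_{b(p)=-\beta}
\frac{u(p)\,g(p)\,D_\beta\phi(\sigma p)}{db(p)} .
\end{split}
\end{equation}

Let $\beta\to0$ through admissible values. The points $p$ are bounded in number
and approach zeros $q$ of $b$. Let $t$ be a coordinate at $q$. Put $\iota_q=1$
if $q\in F$, and $\iota_q=0$ otherwise. The square of a frame of $\cL$ near $q$
is comparable to $t^{-\iota_q}dt$. Also $db/dt$ is comparable to $b/t$, and
$|u|\le|a|+|b|$. So each term of the second sum in \eqref{HK} is
$$O\big(|t|^{1-\iota_q-\nu_q}|g|\big).$$
It tends to $0$ provided that
\begin{equation}\label{cond}
\ord_qg\ge\nu_q+\iota_q\qquad\text{at every zero $q$ of $b$.}
\end{equation}

Since $\chi$ is even and $\phi(\sigma p,z)=\phi(p,-z)$, we have
$g(\sigma p)=-g(p)$. For a pair $q\ne\sigma q$, \eqref{cond} therefore imposes
at most $\nu_q$ linear conditions on $\chi$ in all. At $q\in F$ the section $g$
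is odd, and \eqref{cond} imposes at most $\nu_q/2$ conditions. By \eqref{m} the
total is at most $m$. If $\chi$ satisfies these conditions, Lemma~\ref{l:id}
yields
$$(H_\beta\chi,\chi)\ge2\re(\chi,H_\beta K_\beta\chi)\longrightarrow0 .$$
Hence $(H_0\chi,\chi)\ge0$.
\end{proof}

\begin{proposition}\label{p:open}
If $\p X\ne\emptyset$, then $E(f)\le16\pi m$.
\end{proposition}

\begin{proof}
The quotient of $T$ by $z\mapsto-z$ is conformally $S^2$. The measure
$4w\,dx\,dy$ is the pullback of a density $W\ge0$ on the round sphere, of total
mass $2|T|\av w=E(f)/2$. The Dirichlet integral is conformally invariant, so
Lemma~\ref{l:evenindex} gives $N(\min(W,C))\le m$ for every $C>0$. By (F1) and
(F2), $\int\min(W,C)\le8\pi m$. Now let $C\to\infty$.
\end{proof}

\section{Eigenvalues of even order}

Proposition~\ref{p:index} says that $m\le\lceil N(f)/2\rceil$. Together with
Propositions~\ref{p:closed} and \ref{p:open}, this proves the following.

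\begin{theorem}\label{t:energy}
Every harmonic map $f$ from a $2$-torus to a round sphere of any dimension
satisfies $E(f)\le16\pi\lceil N(f)/2\rceil$.
\end{theorem}

When $|df|$ is constant, this is van der Corput's lattice point theorem for a
disc.

\begin{theorem}\label{t:even}
Let $\cC$ be any conformal class on the torus, and let $k\ge2$ be even. Then
$\lambda_k$ has no maximal metric in $\cC$, and
$$\Lambda_k(\cC)=\Lambda_{k-1}(\cC)+8\pi .$$
\end{theorem}

\begin{proof}
If there were a maximal metric, (F4) and Theorem~\ref{t:energy} would give
$\Lambda_k(\cC)\le8\pi k$. But (F3) gives
$\Lambda_k(\cC)\ge\Lambda_1(\cC)+8\pi(k-1)>8\pi k$. So there is none, and the
identity follows from (F3).
\end{proof}

\begin{corollary}
In every conformal class on the torus, $\Lambda_2(\cC)=\Lambda_1(\cC)+8\pi$. For
every even $k\ge2$, $\Lambda_k(T^2)=\Lambda_{k-1}(T^2)+8\pi$.
\end{corollary}

With \cite{Na}, the case $k=2$ recovers the value $8\pi^2/\sqrt3+8\pi$ found in
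\cite{Pi}.

\section{Eigenvalues of odd order}

Let $T_L=(\R/L\Z)\times(\R/2\pi\Z)$, with coordinates $(x,y)$ and conformal
class $\cC_L$. Define the excess
$$\mathcal E_k(L)=\Lambda_k(\cC_L)-8\pi k .$$
By (F3) it is positive and nondecreasing in $k$. In this section $k$ is fixed,
$L$ is large, constants may depend on $k$, and $\varepsilon=L^{-3}$.

The potential $2\sech^2x$ is that of a round sphere, and has mass $8\pi$ on the
infinite cylinder. The equation $\eta''+2\sech^2x\;\eta=0$ has the solutions
$\tanh x$ and $x\tanh x-1$. They show that, for functions of $x$ alone, such a
sphere acts as a change of sign together with a shortening of the cylinder by
$2$. A pair of spheres thus only shortens the torus, and this will raise the
excess.

For the other Fourier modes in $y$ we use the following fact. If an interval $I$
contains $0$ and $2\sech^2x\le\varepsilon$ at its ends, then
\begin{equation}\label{neu}
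\int_I|\eta'|^2+(1+\varepsilon-2\sech^2x)|\eta|^2\ge0
\qquad\text{for all }\eta\in H^1(I).
\end{equation}
Indeed, $\sech x+\frac\varepsilon2\cosh x$ is a positive supersolution with
nonnegative outward derivative.

The limit in the next lemma is known \cite{KM,Kang2}. We include a short proof.

\begin{lemma}\label{l:size}
$\mathcal E_k(L)\ge1/L$ for large $L$, and $\mathcal E_k(L)\to0$ as
$L\to\infty$.
\end{lemma}

\begin{proof}
For $|x|\le L/2$ let
$V=2\sech^2x-\varepsilon+4L^{-2}\mathbf 1_{\{|x|>L/4\}}$. Its integral is
$8\pi+4\pi/L+O(L^{-2})$. By (F1), the first assertion follows if $N(V)\le1$. On
the modes $\eta(x)e^{ijy}$ with $j\ne0$, the form $Q_V$ is nonnegative by
\eqref{neu}. For $j=0$ we drop the term $-\varepsilon$, and treat odd and even
$\eta$ on $[0,L/2]$.

An odd $\eta$ vanishes at both ends. Write $\eta=h\xi$ with $h=\tanh x$. Since
$h$ is increasing,
$$\int\eta'^2-2\sech^2x\;\eta^2=\int h^2\xi'^2\ge4L^{-2}\int\eta^2 .$$

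For even $\eta$ take $h=x\tanh x-1$, let $x_0$ be its positive zero, and impose
the one condition $\eta(x_0)=0$. The interval $[0,x_0]$ contributes
$\int h^2\xi'^2\ge0$. On $[x_0,L/2]$ the function $h$ increases and
$h'/h\ge1/x$. So on this interval
$$\int\eta'^2-2\sech^2x\;\eta^2\ge\int h^2\xi'^2+\frac2L\,\eta(L/2)^2,$$
$$\int_{L/4}^{L/2}\eta^2\le\frac{L^2}8\int h^2\xi'^2+\frac L2\,\eta(L/2)^2 .$$
Hence $N(V)\le1$.

For the limit, let $V\ge0$ satisfy $N(V)\le k$. By (F2), some band $B$ of length
$\sqrt L$ carries mass $O(L^{-1/2})$. Replace $V$ by $0$ on $B$. Let
$\chi(x)\in[0,1]$ equal $1$ outside $B$ and vanish near its middle circle, with
$|\chi''|\le C/L$. Cut $T_L$ along that circle, and regard the result as an
annulus in $S^2$. For a function $\eta$ on $S^2$,
$$Q_V(\chi\eta)=\int\chi^2|d\eta|^2-(V+\chi\chi'')\eta^2
\le\int_{S^2}|d\eta|^2-\int(V-CL^{-1}\mathbf 1_B)\eta^2 .$$
The form on the right thus has index at most $k$. By (F1) and (F2),
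$\int V\le8\pi k+O(L^{-1/2})$.
\end{proof}

\begin{lemma}\label{l:insert}
$\mathcal E_{k+2}(L+2)\ge\mathcal E_k(L)-CL^{-3}\log^2L$ for large $L$.
\end{lemma}

\begin{proof}
We may replace $k$ by the least positive index with the same excess at $L$. By
(F3) and (F4) there is then a harmonic map $f:T_L\to S^n$ such that $V=|df|^2$
satisfies $\int V=\Lambda_k(\cC_L)$ and $N(V)\le k$.

\emph{A neck.} The Hopf differential is constant, so $|f_x|^2-|f_y|^2$ is a
constant $c_0$. With $c=\max(c_0,0)$ we have
$$0\le V-c\le2|f_y|^2$$
on all of $T_L$. Since $N(V)\le k$, it follows that $c\le(2\pi k/L)^2$.

The energy is bounded by (F2), so some band of length $\delta L$ has energy as
small as we wish, with $\delta>0$ independent of $L$. The small energy estimate
gives $V\le1/2$ on it, at distance at least $1$ from its ends. The constants do
not depend on $n$, since the estimate uses only the Bochner inequality
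$V_{xx}+V_{yy}\ge-2V^2$. As in \cite{Pa}, the function
$\Theta(x)=\int|f_y|^2dy$ satisfies there
$$\Theta''=2\int\big(|f_{xy}|^2+|f_{yy}|^2-V|f_y|^2\big)\,dy\ge\Theta .$$
So $\Theta$ is exponentially small in $L$ on the middle half of the band.

Put $r=\log^2L$, and place $x=0$ at the centre of the band. Lower $V$ to the
constant $c$ on $|x|\le2r-1$. This does not increase the index, and the loss of
mass is exponentially small.

\emph{The replacement.} Replace the band $|x|\le2r-1$ by the band $|x|\le2r$
with the potential
$$W(x)=2\sech^2(|x|-r)+\mu\mathbf 1_{\{|x|<1\}}-\varepsilon,
\qquad\mu=(2r-1)c .$$
We obtain a potential $\tilde V$ on $T_{L+2}$ with
$$\int\tilde V=\Lambda_k(\cC_L)+16\pi-O(r\varepsilon).$$
By (F1) it suffices to prove $N(\tilde V)\le k+2$.

On the new band, split a function into a solution of the equation with the same
boundary values and a function vanishing on the boundary. The two parts are
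$Q_{\tilde V}$-orthogonal. We shall show two things. First, the Dirichlet
problem on the new band is nondegenerate of index $2$. Second, for given
boundary values the solution on the new band has at least the energy of the
solution on the old band. Together these give $N(\tilde V)\le N(V)+2$.

We separate the modes $\eta(x)e^{ijy}$, and the parts even and odd in $x$. We
then work on half of each band, with boundary value $1$. On the old band the
Dirichlet problem is positive, so solutions minimize energy. Trial functions
show that the energy on the old half band is at most
\begin{equation}\label{old}
\begin{cases}
-\mu&j=0,\ \eta\text{ even},\\
1/(2r-1)&j=0,\ \eta\text{ odd},\\
|j|\coth\big(|j|(2r-1)\big)&j\ne0 .
\end{cases}
\end{equation}

Let $j\ne0$. On the new half band the interval $[0,1]$ contributes a nonnegative
amount, because $W<1$ there. So does $[1,3r/2]$, by \eqref{neu}. On $[3r/2,2r]$
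we have $W\le-\varepsilon/2$. The form is positive definite on this interval,
and contributes at least $\kappa\tanh(\kappa r/2)$, where
$\kappa^2=j^2+\varepsilon/2$. This exceeds \eqref{old}, because
$e^{-|j|r}=o(\varepsilon/j^2)$ uniformly in $j$. The same decomposition shows
that the Dirichlet problem is positive on these modes.

Let $j=0$. The energy of a solution is then $\eta'(2r)/\eta(2r)$. Consider first
the potential $2\sech^2(x-r)$ alone, and put $\xi=x-r$. Up to errors smaller
than any power of $L^{-1}$, the even and odd solutions on $[0,2r]$ are
$$\eta_+=\tanh\xi,\qquad\eta_-=(\xi+r-1)\tanh\xi-1 .$$
At $x=2r$ the pair $(\eta,\eta')$ is $(1,0)$ for the first and $(2r-2,1)$ for
the second. Each has exactly one zero in $(0,2r)$. By Sturm's theorem, the
Dirichlet index on the whole band is $2$.

The remaining part $W_1=\mu\mathbf 1_{[0,1]}-\varepsilon$ of the potential has
$L^1$ norm $O(rL^{-2})$. By variation of constants, it changes the solutions by
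$O(r^CL^{-2})$ in $C^1$. Their values at $2r$ stay nonzero as $W_1$ is switched
on, so the Dirichlet problem stays nondegenerate of index $2$. The odd energy is
$$\frac1{2r-2}+O(r^CL^{-2})>\frac1{2r-1}.$$
By the Wronskian identity, the even energy is
$$-\int_0^{2r}W_1\eta_+^2+O(r^CL^{-4})
=-\mu+(2r-2)\varepsilon+O(r^CL^{-4})>-\mu .$$
Both exceed \eqref{old}, and the lemma follows.
\end{proof}

\begin{theorem}\label{t:odd}
For every odd $k\ge3$ there are arbitrarily large $L$ such that
$$\Lambda_k(\cC_L)>\Lambda_{k-1}(\cC_L)+8\pi .$$
For these $L$, the eigenvalue $\lambda_k$ has a maximal metric in $\cC_L$.
\end{theorem}

\begin{proof}
By Theorem~\ref{t:even}, $\mathcal E_{k-1}=\mathcal E_{k-2}$. If the first
assertion were false, we would have $\mathcal E_k(L)=\mathcal E_{k-2}(L)$ for
all large $L$. Lemma~\ref{l:insert} would then give
$$\mathcal E_{k-2}(L)-\mathcal E_{k-2}(L+2)\le CL^{-3}\log^2L .$$
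Sum this over $L,L+2,L+4,\dots$, and use the limit in Lemma~\ref{l:size}. We get
$\mathcal E_{k-2}(L)\le CL^{-2}\log^2L$, which contradicts the lower bound in
the same lemma. The maximal metric exists by (F3).
\end{proof}

Since $\lambda_1$ has a maximal metric in every class, Theorems~\ref{t:even} and
\ref{t:odd} answer the question raised in the Introduction.

\begin{theorem}
Let $k\ge1$. The eigenvalue $\lambda_k$ has a maximal metric in some conformal
class on the torus if and only if $k$ is odd.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{Bu} F.~E.~Burstall, \emph{Harmonic tori in spheres and complex
projective spaces}, J. Reine Angew. Math. 469 (1995).

\bibitem{CE} B.~Colbois and A.~El Soufi, \emph{Extremal eigenvalues of the
Laplacian in a conformal class of metrics: the ``conformal spectrum''}, Ann.
Global Anal. Geom. 24 (2003).

\bibitem{EG} M.~Eddaoudi and A.~Girouard, \emph{Upper bounds for the second
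nonzero eigenvalue of the Laplacian via folding and conformal volume},
arXiv:2501.08761.

\bibitem{Ej} N.~Ejiri, \emph{The boundary of the space of full harmonic maps of
$S^2$ into $S^{2m}(1)$ and extra eigenfunctions}, Japan. J. Math. 24 (1998).

\bibitem{EI} A.~El Soufi and S.~Ilias, \emph{Laplacian eigenvalue functionals
and metric deformations on compact manifolds}, J. Geom. Phys. 58 (2008).

\bibitem{GNS} A.~Grigor'yan, N.~Nadirashvili and Y.~Sire, \emph{A lower bound
for the number of negative eigenvalues of Schr\"odinger operators},
J. Differential Geom. 102 (2016).

\bibitem{Hi} N.~J.~Hitchin, \emph{Harmonic maps from a $2$-torus to the
$3$-sphere}, J. Differential Geom. 31 (1990).

\bibitem{Kang1} F.~Kang, \emph{An improved upper bound for the second eigenvalue
on tori}, arXiv:2506.05846.

\bibitem{Kang2} F.~Kang, \emph{An upper bound for the second conformal
eigenvalue on $2$-tori}, arXiv:2612.02700.

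\bibitem{KLO} C.-Y.~Kao, R.~Lai and B.~Osting, \emph{Maximization of
Laplace--Beltrami eigenvalues on closed Riemannian surfaces}, ESAIM Control
Optim. Calc. Var. 23 (2017).

\bibitem{Ka1} M.~Karpukhin, \emph{Index of minimal spheres and isoperimetric
eigenvalue inequalities}, Invent. Math. 223 (2021).

\bibitem{KM} M.~Karpukhin and V.~Medvedev, \emph{On the
Friedlander--Nadirashvili invariants of surfaces}, Math. Ann. 379 (2021).

\bibitem{KNPP1} M.~Karpukhin, N.~Nadirashvili, A.~V.~Penskoi and I.~Polterovich,
\emph{An isoperimetric inequality for Laplace eigenvalues on the sphere},
J. Differential Geom. 118 (2021).

\bibitem{KNPP2} M.~Karpukhin, N.~Nadirashvili, A.~V.~Penskoi and I.~Polterovich,
\emph{Conformally maximal metrics for Laplace eigenvalues on surfaces},
arXiv:2003.02871.

\bibitem{Ko} G.~Kokarev, \emph{Variational aspects of Laplace eigenvalues on
Riemannian surfaces}, Adv. Math. 258 (2014).

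\bibitem{KN} I.~Krichever and N.~Nekrasov, \emph{Novikov--Veselov symmetries of
the two-dimensional $O(N)$ sigma model}, SIGMA 18 (2022), 006.

\bibitem{MM} H.~Ma and Y.~Ma, \emph{Totally real minimal tori in
$\mathbb CP^2$}, Math. Z. 249 (2005).

\bibitem{Mo} E.~Morozov, \emph{Rotationally symmetric critical metrics for
Laplace eigenvalues on tori in a conformal class}, arXiv:2601.19196.

\bibitem{Na} N.~Nadirashvili, \emph{Berger's isoperimetric problem and minimal
immersions of surfaces}, Geom. Funct. Anal. 6 (1996).

\bibitem{OS} A.~Ostrowski and H.~Schneider, \emph{Some theorems on the inertia
of general matrices}, J. Math. Anal. Appl. 4 (1962).

\bibitem{Pa} T.~H.~Parker, \emph{Bubble tree convergence for harmonic maps},
J. Differential Geom. 44 (1996).

\bibitem{Pe1} R.~Petrides, \emph{Existence and regularity of maximal metrics for
the first Laplace eigenvalue on surfaces}, Geom. Funct. Anal. 24 (2014).

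\bibitem{Pe2} R.~Petrides, \emph{On the existence of metrics which maximize
Laplace eigenvalues on surfaces}, Int. Math. Res. Not. (2018).

\bibitem{Pi} A.~Pigazzini, \emph{The Kao--Lai--Osting conjecture for the second
Laplace eigenvalue on Riemannian two-tori}, arXiv:2611.31024.

\bibitem{PS} U.~Pinkall and I.~Sterling, \emph{On the classification of constant
mean curvature tori}, Ann. of Math. 130 (1989).

\bibitem{Sh} R.~A.~Sharipov, \emph{Minimal tori in the five-dimensional sphere
in $\C^3$}, Theoret. and Math. Phys. 87 (1991).

\bibitem{VN} A.~P.~Veselov and S.~P.~Novikov, \emph{Finite-zone,
two-dimensional, potential Schr\"odinger operators. Explicit formulas and
evolution equations}, Soviet Math. Dokl. 30 (1984).

\end{thebibliography}
\end{document}
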